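\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{enumerate}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}

\begin{document}
\title{Negative mass in Calabi-Yau compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dai's positive mass theorem applies to spin manifolds asymptotic to $\R^n\times K$, where $K$ is closed, simply connected and has a parallel spinor. We show that, in contrast with the asymptotically Euclidean case, the theorem is false without a spin assumption. Let $K$ be a K3 surface, a quintic threefold, a simply connected fibred Calabi-Yau threefold or a twisted connected sum $G_2$-manifold, and let $M$ carry a metric of non-negative scalar curvature asymptotic to $\R^n\times K$, $n\geq3$. We prove that the positive mass theorem holds on $M$ if and only if the universal cover of $M$ is spin. Otherwise, every real number is the mass of a vacuum initial data set on $M$. The main new ingredient holds for every closed Ricci-flat $K$: the existence of data with negative mass is invariant under Ricci-flat deformations of $K$.
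\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the sign of the total energy in spacetimes with compact directions. The ground state of such a theory is a product $\R^{1+n}\times K$, with $K$ a closed Ricci-flat manifold. When $K$ is a point, the positive mass theorem of Schoen and Yau \cite{SY79} and Witten \cite{Wit81} says that the ground state minimizes the energy. Witten's proof requires a spin structure, but the theorem does not: see \cite{BW26} and the references given there for a proof in all dimensions. When $K$ is a circle, Witten found nontrivial vacuum data of zero mass \cite{Wit82}, and Brill, Pfister and Horowitz found data of negative mass \cite{BP89,BH91}. These examples rely on the fundamental group of $K$, since the circle at infinity is filled in by a disc. The internal spaces most used in string theory are Calabi-Yau and $G_2$-manifolds, and the simply connected ones have no such circle. For them, Dai proved that the mass is non-negative on every \emph{spin} manifold asymptotic to $\R^n\times K$ with non-negative scalar curvature \cite{Dai04}. We ask whether this is a property of the Einstein equations alone, as it is in the Euclidean case, or whether it depends on the spin structure.

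Several related results are known. Huneau and V\^alcu solved the constraint equations on $\R^n\times\T^m$ by the conformal method, and raised the question of initial data for other internal spaces \cite{HV21}. Stability under small perturbations was proved in \cite{HSW23} for $\R^{1+3}\times S^1$, and in \cite{ABWY23} for $K$ of special holonomy and $n\geq9$. For flat $K$, positive mass theorems were obtained by Minerbe under a spin condition \cite{Min09}, and by Chen, Liu, Shi and Zhu without one \cite{LSZ21,CLSZ21}. The latter authors show, in total dimension at most seven, that it suffices for $\pi_1(K)$ to inject into the fundamental group of the initial slice. That condition holds trivially when $K$ is simply connected. Hertog, Horowitz and Maeda discovered that Calabi-Yau compactifications allow regions of negative effective energy density \cite{HHM03}, but their data live on $\R^3\times K$, where Dai's theorem applies. A recent physical discussion of the role of these theorems can be found in \cite{GMSV20}. To our knowledge, no example of negative total mass was known for a simply connected $K$.

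\subsection{Preliminaries}
Throughout, $n\geq3$, and $(K,k)$ is a closed connected Ricci-flat manifold of dimension $m\geq1$. We write $d=n+m$ and $r=|x|$ for $x\in\R^n$, and we denote by $\zeta=dx^2+k$ the product metric. The constraint equations for a metric $g$ and a second fundamental form $\Pi$ read
\[
R_g+(\tr_g\Pi)^2-|\Pi|_g^2=2\rho,\qquad \dv_g\Pi-\nabla\tr_g\Pi=J .
\]
Maximal data with $\rho\geq0$ satisfy $R_g\geq0$, and a scalar-flat metric gives a vacuum solution with $\Pi=0$. We therefore state everything in terms of scalar curvature.

\begin{df}
A \emph{Kaluza-Klein manifold with fibre $K$} is a connected $d$-manifold $M$ obtained by attaching the end $\{r\geq r_0\}\times K$ to a compact manifold with boundary $S^{n-1}\times K$. A smooth metric $g$ on $M$ is \emph{admissible} if $R_g\in L^1$ and, on the end,
\[
|g-\zeta|+r|\nabla_\zeta g|+r^2|\nabla_\zeta^2g|=O(r^{-\sigma})\quad\text{for some }\sigma>\frac{n-2}{2}.
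\]
Its \emph{mass} is
\[
E(g)=\lim_{r\to\infty}\int_{S_r\times K}\big(\dv_\zeta g-\nabla\tr_\zeta g\big)(\partial_r).
\]
We denote by $\widehat M=M\cup(\{\infty\}\times K)$ the closed manifold obtained by compactifying $\R^n$ to $S^n$.
\end{df}

Up to a positive factor, $E$ is the mass used in \cite{Dai04}. Since $\zeta$ is Ricci-flat, we have
\begin{equation}\label{linR}
R_g=\dv_\zeta\big(\dv_\zeta g-\nabla\tr_\zeta g\big)+O(r^{-2-2\sigma}).
\end{equation}
Hence the limit exists, and it can also be computed on the boundaries of large cubes.

A \emph{deformation} of $(K,k)$ is a Riemannian manifold isometric to the endpoint of a smooth path of Ricci-flat metrics on $K$ starting at $k$. This is an equivalence relation, and it includes rescalings. The next definition is by induction on the dimension. Convergence is meant in the smooth pointed Cheeger-Gromov sense.

\begin{df}\label{dfcoll}
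A circle is \emph{collapsible}. For $m\geq2$, we call $(K,k)$ \emph{collapsible} if it has deformations $(K,k_i)$ and points $p_i$ such that $(K,k_i,p_i)$ converges to a Riemannian product $\R^b\times F$, where $1\leq b<m$ and $F$ is collapsible.
\end{df}

The standard internal spaces have this property.

\begin{prp}\label{prpex}
The following are collapsible:
\begin{enumerate}[(a)]
\item closed Ricci-flat manifolds with infinite fundamental group;
\item K3 surfaces;
\item projective Calabi-Yau manifolds that fibre holomorphically over a normal projective variety of positive dimension, with general fibre a torus or a K3 surface, and in particular all fibred Calabi-Yau threefolds;
\item smooth hypersurfaces of degree $q+2$ in $\CP^{q+1}$, $q\geq2$, such as quintic threefolds;
\item twisted connected sum $G_2$-manifolds and their deformations.
\end{enumerate}
In (b), (c) and (d), the complex structure may be deformed through K\"ahler manifolds, and $k$ may be any Ricci-flat K\"ahler metric.
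\end{prp}

\subsection{Main results}
Our main theorem determines, for every topology, whether the positive mass theorem holds.

\begin{thm}\label{thmain}
Let $(K,k)$ be collapsible and simply connected, with a nonzero parallel spinor. Let $M$ be a Kaluza-Klein manifold with fibre $K$.
\begin{enumerate}[(i)]
\item If $\widehat M$ has no metric of positive scalar curvature, then $M$ has no admissible metric with $R_g\geq0$.
\item If $\widehat M$ has a metric of positive scalar curvature and the universal cover of $M$ is spin, then $M$ has admissible scalar-flat metrics, and $E(g)\geq0$ for every admissible metric with $R_g\geq0$.
\item If $\widehat M$ has a metric of positive scalar curvature and the universal cover of $M$ is not spin, then every real number is the mass of an admissible scalar-flat metric on $M$.
\end{enumerate}
\end{thm}

\noindent\textbf{Comments on Theorem \ref{thmain}.}
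\begin{enumerate}
\item The substance of the theorem is (iii). The inequality in (ii) is Dai's argument, carried out on a covering space.
\item The metric $k$ is not assumed to be close to a degenerate one. For instance, (iii) holds at every point of the moduli space of the K3 surface or of the quintic.
\item Near infinity, the metrics in (iii) have the form $(1+v)^{4/(d-2)}\zeta$. The average of $v$ over $K$ is $O(r^{2-n})$, and the rest of $v$ decays exponentially. In the notation of \cite{HV21}, extended to the fibre $K$, we have $v\in W^p_{s,\delta,\gamma}$ on the end for all $p,s,\gamma$ and all $\delta<n-2-\frac np$.
\item In case (iii) there are nontrivial vacuum data of zero mass, which is the energetic requirement for a decay of the kind described in \cite{Wit82}. We do not construct an instanton. These data are not small perturbations of $\R^n\times K$, so there is no conflict with dynamical stability.
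\item We do not know whether (iii) holds for internal spaces that are not collapsible, beyond those of Remark \ref{rkmore}.
\end{enumerate}

The simplest case is the following.

\begin{cor}\label{cormain}
Let $K$ be as in Theorem \ref{thmain}, and let $M$ be simply connected and not spin, for example
\[
M=(\R^n\times K)\,\#\,(\CP^2\times S^{d-4}).
\]
Then $M$ carries vacuum initial data of every real mass. It also carries a metric with $R_g\geq0$ and $R_g\not\equiv0$ which is equal to $\zeta$ outside a compact set.
\end{cor}

Behind these results is a principle that requires no hypothesis on $K$. Let $e_n(K,k)$ be the infimum of $E(g)$ over all Kaluza-Klein manifolds with fibre $K$ and all admissible metrics with $R_g\geq0$.

\begin{thm}\label{thdef}
For every closed connected Ricci-flat manifold $(K,k)$, the number $e_n(K,k)$ is either $0$ or $-\infty$, and it is invariant under deformations of $(K,k)$. It equals $-\infty$ if $(K,k)$ is collapsible.
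\end{thm}

Here is the idea. Far out in the moduli space, a region of $K$ looks like the product of a circle with a large flat ball. The circle may be contractible in $K$, but one can still insert a Brill-Horowitz bubble there. The difficulty is to return to the given metric $k$, because varying the internal metric over $\R^n$ costs energy. We pay for this by filling a large cube with copies of the bubble. Outside the cube, the internal metric can then be moved by a definite amount, which does not depend on how weak the original bubble was. The result is a new and much larger bubble, and finitely many repetitions lead back to $k$.

\medskip
\noindent\textbf{The structure of the paper.} \textbf{Section \ref{secconf}} expresses the mass through the quadratic form of the conformal Laplacian. \textbf{Section \ref{secbub}} is the core of the argument: we construct bubbles, transport them along deformations, and prove Theorem \ref{thdef}. In \textbf{Section \ref{secex}}, we deduce Proposition \ref{prpex} from known results on degenerations of Ricci-flat metrics. In \textbf{Section \ref{sectop}}, we use surgery to prescribe the topology, and prove Theorem \ref{thmain} and Corollary \ref{cormain}.

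\section{The conformal method on Kaluza-Klein manifolds}\label{secconf}

\subsection{Notation and basic inequalities}
We use the sign convention $\Delta_g=-\dv_g\nabla$ and set
\[
a=\frac{4(d-1)}{d-2},\qquad L_g=a\Delta_g+R_g,\qquad Q_{g,\Omega}(u)=\int_\Omega\big(a|\nabla u|_g^2+R_gu^2\big)\,dv_g .
\]
We write $Q_g$ when $\Omega$ is the whole manifold. The scalar curvature of $\varphi^{4/(d-2)}g$ is $\varphi^{-(d+2)/(d-2)}L_g\varphi$.

Let $\Omega$ be a compact connected Lipschitz domain. We say that $g$ is \emph{positive on $\Omega$} if $Q_{g,\Omega}(u)>0$ for every nonzero $u\in H^1(\Omega)$. No boundary condition is imposed on $u$. We use two elementary properties.
\begin{itemize}
\item[(P1)] If $g$ is positive on $\Omega$, then $Q_{g,\Omega}(u)\geq c\|u\|^2_{H^1(\Omega)}$ for some $c>0$, by Rellich's theorem. So every metric that is $C^2$-close to $g$ is positive on $\Omega$.
\item[(P2)] If $g$ is positive on $\Omega$, and $\Omega'\supset\Omega$ is another such domain with $R_g\geq0$ on $\Omega'\setminus\Omega$, then $g$ is positive on $\Omega'$. Indeed, $Q_{g,\Omega'}(u)\leq0$ forces $u=0$ on $\Omega$ and $\nabla u=0$ on $\Omega'$.
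\end{itemize}

It is convenient to work with cubes. Let $|x|_\infty=\max_i|x^i|$ and
\[
I_T=[-T,T]^n,\qquad \Sigma_T=\partial I_T\times K,\qquad A_T=\{T\leq|x|_\infty\leq2T\}\times K,
\]
and for large $T$ let $M_T=M\setminus\{|x|_\infty>T\}$. We fix a smooth function $\chi:\R^n\to[0,1]$, equal to $0$ near $I_1$ and to $1$ near $\{|x|_\infty\geq2\}$, and we put $\chi_T(x)=\chi(x/T)$. For an admissible metric $g$, the truncated metric $g_T=g+\chi_T(\zeta-g)$ equals $g$ on $M_T$ and $\zeta$ outside $M_{2T}$. It satisfies
\begin{equation}\label{trunc}
|g_T-\zeta|\leq CT^{-\sigma},\qquad |R_{g_T}|\leq CT^{-2-\sigma}\qquad\text{on }A_T .
\end{equation}

\begin{lm}
There is a constant $P=P(n)$ such that the following inequalities hold, with the product measures. If $u\in H^1(A_T)$ and $\Sigma$ is either $\Sigma_T$ or $\Sigma_{2T}$, then
\begin{equation}\label{poinc}
\frac1{T^2}\int_{A_T}u^2\leq P\Big(\int_{A_T}|\nabla_xu|^2+\frac1T\int_\Sigma u^2\Big).
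\end{equation}
If $v$ is smooth and vanishes for large $r$, then
\begin{equation}\label{hardy}
\frac1T\int_{\Sigma_T}v^2+\int_{|x|_\infty\geq T}\frac{v^2}{r^2}\leq P\int_{|x|_\infty\geq T}|\nabla_xv|^2 .
\end{equation}
\end{lm}

\begin{proof}
We may fix a point of $K$ and, by scaling, take $T=1$. Then \eqref{poinc} is the Poincar\'e inequality with a boundary term on a connected Lipschitz domain. An integration by parts gives
\[
\int_{r_1}^\infty v^2r^{n-3}\,dr\leq\frac4{(n-2)^2}\int_{r_1}^\infty(\partial_rv)^2r^{n-1}\,dr
\]
on each ray and for each $r_1>0$. Together with the trace inequality, this proves \eqref{hardy}.
\end{proof}

\subsection{The Hamiltonian equation}
In the rest of this section, $g$ is a metric on $M$ which equals $\zeta$ outside a compact set. Let $H$ be the completion of $C_c^\infty(M)$ for the norm $\|\nabla v\|_{L^2}$. By \eqref{hardy}, every $v\in H$ satisfies $v/r\in L^2$ on the end, so $1\notin H$. By \eqref{hardy} and the Poincar\'e inequality, $H$ embeds continuously in $H^1_{loc}$, and hence compactly in $L^2_{loc}$. Since $R_g$ has compact support, $Q_g$ is a continuous quadratic form on $\R\oplus H$.

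We call $g$ \emph{coercive} if it equals $\zeta$ outside a compact set and $Q_g(v)\geq c\|\nabla v\|_{L^2}^2$ on $H$ for some $c>0$. This is the analogue of the condition of Cantor and Brill \cite{CB81}. We define
\[
\mu(g)=\inf_{u\in1+H}Q_g(u).
\]
As in \cite{HV21}, the average over $K$ and the remainder behave differently at infinity.

\begin{lm}\label{lmasym}
If $v\in H$ is harmonic near infinity, then $v=\alpha r^{2-n}+O(r^{1-n})$ for some $\alpha\in\R$. This expansion can be differentiated, and each derivative gains a factor $r^{-1}$. For large $r$, the average of $v$ on $S_r\times K$ is exactly $\alpha r^{2-n}$.
\end{lm}

\begin{proof}
The average $\bar v$ over $K$ is harmonic on an exterior domain of $\R^n$. Since $\bar v/r\in L^2$, the mean value property shows that $\bar v\to0$. The statements for $\bar v$ follow from its expansion in spherical harmonics.

Let $\lambda>0$ be the first nonzero eigenvalue of $\Delta_k$, and let $e(x)=\int_K(v-\bar v)^2\,dv_k$. The Poincar\'e inequality on $K$ shows that $e$ is integrable and that $\sum_i\partial_i^2e\geq2\lambda e$. In particular $e$ is subharmonic, so it tends to zero. The maximum principle gives $e\leq C\exp(-\sqrt{2\lambda}\,r)$. By interior estimates, $v-\bar v$ and all its derivatives decay exponentially.
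\end{proof}

Suppose that a metric $\hat g$ equals $\psi^{4/(d-2)}\zeta$ near infinity, with $\psi-1$ as in Lemma \ref{lmasym}. Then $\hat g$ is admissible, and the definition of the mass gives
\begin{equation}\label{flux}
E(\hat g)=-a\lim_{r\to\infty}\int_{S_r\times K}\partial_r\psi .
\end{equation}

\begin{lm}\label{lmsolve}
Let $g$ be coercive, and let $f\in C_c^\infty(M)$ be non-negative. There is a unique $\varphi_f\in1+H$ with $L_g\varphi_f=f$, and it is smooth and positive. For $f=0$, the metric $\varphi_0^{4/(d-2)}g$ is admissible and scalar-flat, and its mass is $-\mu(g)$.
\end{lm}

\begin{proof}
By coercivity, the functional $Q_g(u)-2\int fu$ has a unique critical point $\varphi_f$ on $1+H$, which is its minimum. Replacing $\varphi_f$ by $|\varphi_f|\in1+H$ does not increase the functional, so $\varphi_f\geq0$. Elliptic regularity and the strong maximum principle show that $\varphi_f$ is smooth and positive. An integration by parts gives $\mu(g)=Q_g(\varphi_0)=a\lim\int_{S_r\times K}\partial_r\varphi_0$, and we conclude with \eqref{flux}.
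\end{proof}

We also need a converse.

\begin{lm}\label{lmsuper}
Let $g=\zeta$ outside a compact set. Let $\psi\in1+H$ be smooth, positive and harmonic near infinity. If $\hat g=\psi^{4/(d-2)}g$ has non-negative scalar curvature, then $g$ is coercive and $-\mu(g)\leq E(\hat g)$.
\end{lm}

\begin{proof}
Let $u=u_\infty+v$, with $u_\infty\in\R$ and $v\in C_c^\infty(M)$. We integrate the identity
\[
a|\nabla u|^2+R_gu^2=a\psi^2\Big|\nabla\frac u\psi\Big|^2+\frac{L_g\psi}{\psi}u^2+a\dv\Big(u^2\frac{\nabla\psi}\psi\Big).
\]
Since $L_g\psi\geq0$, formula \eqref{flux} gives
\[
Q_g(u)\geq a\int\psi^2|\nabla(u/\psi)|^2-u_\infty^2E(\hat g).
\]
With $u_\infty=1$ we get $\mu(g)\geq-E(\hat g)$. With $u_\infty=0$, the embedding $H\subset L^2_{loc}$ applied to $v/\psi$ gives $\int|R_g|v^2\leq CQ_g(v)$. Therefore $a\|\nabla v\|_{L^2}^2\leq(1+C)Q_g(v)$.
\end{proof}

The mass can always be increased. The mechanism is the divergence of the mass at the threshold of coercivity, observed in the Euclidean case by Beig and \'O Murchadha \cite{BO91}.

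\begin{lm}\label{lmall}
If $g$ is coercive, then every number $E_0\geq-\mu(g)$ is the mass of an admissible scalar-flat metric on $M$, of the form given by Lemma \ref{lmsolve}.
\end{lm}

\begin{proof}
On $\mathbb H^2\times\R^{d-2}$, the bottom of the spectrum of $L$ is $\frac a4-2$, which is negative because $d\geq4$. Let $g^1$ be a metric which equals $g$ outside a coordinate ball and contains, inside this ball, an isometric copy of a large ball of $\mathbb H^2\times\R^{d-2}$. Then $Q_{g^1}$ takes a negative value on $H$. For $g^t=(1-t)g+tg^1$, the forms $Q_{g^t}$ on $\R\oplus H$ depend continuously on $t$ in norm. So the function
\[
\kappa(t)=\inf\big\{Q_{g^t}(v):v\in H,\ \|\nabla v\|_{L^2(g^t)}=1\big\}
\]
is continuous, with $\kappa(0)>0>\kappa(1)$. Let $t_*$ be its first zero. On $[0,t_*)$, the metric $g^t$ is coercive and $\mu(g^t)$ is continuous. By Lemma \ref{lmsolve}, it is enough to show that $\mu(g^t)\to-\infty$ as $t\uparrow t_*$.

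We work with the metric $g^{t_*}$ and drop it from the notation. A minimizing sequence for $\kappa(t_*)$ has a weak subsequential limit $v$ with $\int Rv^2=-a$ and $Q(v)\leq0$. Thus $v\neq0$, and $v$ minimizes the non-negative form $Q$ on $H$. Replacing $v$ by $|v|$, we obtain $Lv=0$ and $v>0$. The coefficient $\alpha$ of Lemma \ref{lmasym} is then positive, so
\[
\int Rv=a\lim_{r\to\infty}\int_{S_r\times K}\partial_rv<0 .
\]
For every $s>0$, we have $\limsup_{t\uparrow t_*}\mu(g^t)\leq Q(1+sv)=\int R+2s\int Rv$. We conclude by letting $s\to\infty$.
\end{proof}

\section{Bubbles}\label{secbub}

We replace the condition of negative mass by an open condition on a compact set.

\begin{df}
An \emph{$n$-bubble over $(K,k)$}, of size $\ell$, is a Kaluza-Klein manifold $N$ with end modelled on $\R^n\times K$, together with a metric $g$ which equals $\zeta$ near $\{|x|_\infty\geq\ell\}$ and is positive on $N_\ell$. The bubble is \emph{elementary} if $N$ is obtained from $\R^n\times K$ by surgeries on finitely many disjoint framed circles in $\{|x|_\infty<\ell\}$.
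\end{df}

Bubbles can be placed side by side. Let $W\subset\R^n$ be a finite union of closed cubes of the grid $2\ell\Z^n$. For each of these cubes, we replace its product with $K$ by a copy of $N_\ell$. We call the resulting domain $W^\sharp$. The metrics fit together smoothly, because they equal $\zeta$ near the faces. By (P1) and the trace inequality,
\[
Q_{g,N_\ell}(u)\geq c_0\Big(\int_{N_\ell}|\nabla u|^2+\int_{\partial N_\ell}u^2\Big)
\]
for some $c_0>0$. Summing over the cubes, we get
\begin{equation}\label{tile}
Q_{g,W^\sharp}(u)\geq c_0\Big(\int_{W^\sharp}|\nabla u|^2+\int_{\partial W\times K}u^2\Big).
\end{equation}
The constant $c_0$ depends on the bubble, but not on $W$.

\subsection{Bubbles near a collapsed limit}
The starting point is the ansatz of Brill and Horowitz \cite{BH91}.

\begin{lm}\label{lmcircle}
For every $n\geq3$, there is an elementary $n$-bubble over every circle.
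\end{lm}

\begin{proof}
Let $w$ be a smooth convex non-increasing function on $[1,\infty)$, with $w(1)=1$ and $w=0$ on $[2,\infty)$. The function $U=1-r^{1-n}w$ is positive for $r>1$ and has a simple zero at $r=1$. If $\theta$ has period $4\pi/U'(1)$, then
\[
g=U^{-1}dr^2+r^2g_{S^{n-1}}+U\,d\theta^2
\]
is a smooth metric on $S^{n-1}\times\R^2$. This manifold is obtained from $\R^n\times S^1$ by surgery on $\{0\}\times S^1$, and $g$ is the flat product metric for $r\geq2$. The scalar curvature is
\[
R_g=-U''-\frac{2(n-1)}rU'+\frac{(n-1)(n-2)}{r^2}(1-U)=r^{1-n}w'' .
\]
It is non-negative and not identically zero, so we have a bubble of size $3$. Circles of other lengths are obtained by scaling.
\end{proof}

The next lemma turns some of the noncompact directions of a bubble into directions along $K$.

\begin{lm}\label{lmloc}
Let $(K,k_i,p_i)$ be Ricci-flat and converge to $\R^b\times(F,f)$, with $F$ closed. If there is an elementary $(n+b)$-bubble over $(F,f)$, then for large $i$ there is an elementary $n$-bubble over $(K,k_i)$.
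\end{lm}

\begin{proof}
Let $(N,g)$ be the given bubble, of size $\ell$. Its dimension is $d$, so the constant $a$ is the same in both settings. Let $B=[-\ell,\ell]^b$. There are embeddings $\Phi_i$ of a neighbourhood of $B\times F$ into $K$ such that $h_i=\Phi_i^*k_i-(dy^2+f)$ tends to zero in $C^2$.

We remove $I_\ell\times\Phi_i(B\times F)$ from $\R^n\times K$ and glue in $N_\ell$ by means of $\mathrm{id}\times\Phi_i$. This amounts to performing surgeries on finitely many circles. Let $\beta$ be a cut-off function on $N_\ell$, equal to $1$ near the boundary and supported in a collar where $g$ is the product metric. We use the metric $g+\beta h_i$ on $N_\ell$ and $dx^2+k_i$ elsewhere. This metric is smooth, and by (P1) it is positive on $N_\ell$ for large $i$. Its scalar curvature vanishes outside $N_\ell$. By (P2), it is a bubble of size $\ell+1$.
\end{proof}

\subsection{Deformation of bubbles}
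We come to the main step.

\begin{prp}\label{prpdef}
If there is an $n$-bubble over $(K,k)$, then there is one over every deformation of $(K,k)$. The same holds for elementary bubbles.
\end{prp}

\begin{proof}
Let $(k_s)_{s\in[0,1]}$ be a smooth path of Ricci-flat metrics with $k_0=k$. The existence of a bubble, or of an elementary bubble, is not affected by rescaling the internal metric or by pulling it back under a diffeomorphism. After normalizing the volume and applying Moser's theorem \cite{Mos65}, we may therefore assume that the measure $dv_{k_s}$ does not depend on $s$. (This normalization is familiar from collar constructions such as \cite{MS15}.) Writing $\dot k_s=\partial_sk_s$, we then have $\tr_{k_s}\dot k_s=0$.

\smallskip
\textit{Step 1: the cost of varying the internal metric.} Let $s(x)$ be a smooth function with values in $[0,1]$, and let $g=dx^2+k_{s(x)}$. We claim that
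\begin{equation}\label{cost}
dv_g=dx\,dv_{k_0},\qquad |\nabla u|_g\geq|\nabla_xu|,\qquad R_g=-\frac14|\dot k_s|_{k_s}^2|\nabla s|^2 .
\end{equation}
The first two statements are clear. For the third, recall that a metric $dt^2+\gamma_t$ has scalar curvature
\[
R_{\gamma_t}-2\partial_t(\tr S)-(\tr S)^2-|S|^2,\qquad S=\tfrac12\partial_t\gamma_t .
\]
We apply this successively with $t=x^1,\dots,x^n$. At each step $S=\frac12(\partial_is)\dot k_s$ is trace-free, and the last slice $(K,k_s)$ is scalar-flat. This proves \eqref{cost}.

Let $P$ be the constant in \eqref{poinc}. We choose $\eta>0$ such that
\begin{equation}\label{step}
\frac{\eta^2}4\,\sup|\nabla\chi|^2\,\sup_{[0,1]\times K}|\dot k_s|_{k_s}^2\leq\frac a{2P}.
\end{equation}
This choice involves only the path, and no bubble.

\smallskip
\textit{Step 2: a step of length $\eta$.} Suppose that there is a bubble over $(K,k_{s_0})$, with size $\ell$ and with constant $c_0$ in \eqref{tile}. Let $s_1\in[0,1]$ satisfy $|s_1-s_0|\leq\eta$. We choose a multiple $T$ of $2\ell$ with $T>a/(2c_0)$, and we set
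\[
N'=I_T^\sharp\cup\big(\{|x|_\infty\geq T\}\times K\big).
\]
On $I_T^\sharp$ we keep the metric of the bubbles. On the rest of $N'$ we use
\[
g=dx^2+k_{s(x)},\qquad s(x)=s_0+(s_1-s_0)\chi_T(x).
\]
This defines a smooth metric, equal to $dx^2+k_{s_1}$ near $\{|x|_\infty\geq2T\}$. By \eqref{cost} and \eqref{step}, we have $R_g\geq-\frac a{2P}T^{-2}$ on $A_T$. Hence \eqref{poinc} gives
\[
\int_{A_T}R_gu^2\geq-\frac a2\int_{A_T}|\nabla u|^2-\frac a{2T}\int_{\Sigma_T}u^2 .
\]
Adding \eqref{tile} for $W=I_T$, we obtain
\[
Q_{g,N'_{2T}}(u)\geq c_0\int_{I_T^\sharp}|\nabla u|^2+\frac a2\int_{A_T}|\nabla u|^2+\Big(c_0-\frac a{2T}\Big)\int_{\Sigma_T}u^2 .
\]
The right-hand side is positive for $u\neq0$. So $(N',g)$ is a bubble of size $2T$ over $(K,k_{s_1})$, and it is elementary if the first bubble is.

\smallskip
The new bubble has its own constants $\ell$ and $c_0$, but they only affect the choice of $T$ at the next step. The length $\eta$ stays the same, so we reach $s=1$ after finitely many steps.
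\end{proof}

\begin{cor}\label{corbub}
If $(K,k)$ is collapsible, then for every $n\geq3$ there is an elementary $n$-bubble over $(K,k)$.
\end{cor}

\begin{proof}
We argue by induction on $m$. The case $m=1$ is Lemma \ref{lmcircle}. For $m\geq2$, let $k_i$, $b$ and $F$ be as in Definition \ref{dfcoll}. By induction there is an elementary $(n+b)$-bubble over $F$. Lemma \ref{lmloc} gives an elementary $n$-bubble over some $(K,k_i)$, and Proposition \ref{prpdef} gives one over $(K,k)$.
\end{proof}

\subsection{Bubbles and mass}
Surrounding any data by a shell of bubbles makes the mass as negative as we wish.

\begin{prp}\label{prpwall}
Suppose that there is an $n$-bubble over $(K,k)$, and that $M$ has an admissible metric $g$ with $R_g\geq0$. Then there are Kaluza-Klein manifolds $M'$ with coercive metrics $g'$ such that $\mu(g')$ is arbitrarily large. If the bubble is elementary, then $M'$ is obtained from $M$ by surgeries on finitely many disjoint framed circles in the end.
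\end{prp}

\begin{proof}
Let $T$ be a large multiple of $2\ell$, and let $W=\{2T\leq|x|_\infty\leq3T\}$. In $(M,g_T)$, we replace $W\times K$ by $W^\sharp$, and we call the result $(M',g')$. The scalar curvature is non-negative outside $A_T\cup W^\sharp$. By \eqref{trunc} and \eqref{poinc},
\[
\int_{A_T}|R_{g'}|u^2\leq CT^{-\sigma}\Big(\int_{A_T}|\nabla u|^2+\frac1T\int_{\Sigma_{2T}}u^2\Big).
\]
For large $T$, this is absorbed by the gradient term on $A_T$ and by \eqref{tile}. We obtain a constant $c_1>0$, independent of $T$, such that
\[
Q_{g'}(u)\geq c_1\Big(\int_{M'}|\nabla u|^2+\int_{\Sigma_{3T}}u^2\Big)\qquad\text{for all }u\in\R\oplus H .
\]
In particular $g'$ is coercive. For $u\in1+H$, we apply \eqref{hardy} to $u-1$ on $\{|x|_\infty\geq3T\}$ and find
\[
Q_{g'}(u)\geq\frac{c_2}T\int_{\Sigma_{3T}}\big((u-1)^2+u^2\big)\geq c_3T^{n-2},
\]
with $c_2,c_3>0$ independent of $T$. Thus $\mu(g')\to\infty$ as $T\to\infty$.
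\end{proof}

In the other direction, we have the following variant of Lohkamp's reduction \cite{Loh99}.

\begin{lm}\label{lmneg}
If $g$ is admissible, $R_g\geq0$ and $E(g)<0$, then $(M,g_T)$ is a bubble for large $T$.
\end{lm}

\begin{proof}
Formula \eqref{linR} holds for $g_T$, uniformly in $T$. Since $2+2\sigma>n$, the divergence theorem gives
\[
\int_{A_T}R_{g_T}\,dv_{g_T}=-E(g)+o(1).
\]
We write $u\in H^1(A_T)$ as $u_0+v$, where $u_0$ is constant and $v$ has mean zero for $\zeta$. The first nonzero Neumann eigenvalue of the product $(A_T,\zeta)$ is at least $cT^{-2}$, so $\|v\|_{L^2}\leq CT\|\nabla v\|_{L^2}$. By \eqref{trunc} and the Cauchy-Schwarz inequality,
\[
Q_{g_T,A_T}(u)\geq\big(|E(g)|-o(1)\big)u_0^2-CT^{\frac{n-2}2-\sigma}|u_0|\,\|\nabla v\|_{L^2}+(a-CT^{-\sigma})\|\nabla v\|_{L^2}^2 .
\]
As $\sigma>\frac{n-2}2$, the metric $g_T$ is positive on $A_T$ for large $T$. By (P2), it is positive on $M_{2T}$.
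\end{proof}

\begin{proof}[Proof of Theorem \ref{thdef}]
The product metric shows that $e_n(K,k)\leq0$. If $e_n(K,k)<0$, there is an $n$-bubble by Lemma \ref{lmneg}. If there is an $n$-bubble, then Proposition \ref{prpwall} with $M=\R^n\times K$ and Lemma \ref{lmsolve} give $e_n(K,k)=-\infty$. So $e_n(K,k)$ is $-\infty$ when a bubble exists and $0$ otherwise. The remaining statements follow from Proposition \ref{prpdef} and Corollary \ref{corbub}.
\end{proof}

\section{Collapsible manifolds}\label{secex}

We begin with two standard facts. First, if Ricci-flat metrics converge in $C^0$ on compact sets to a smooth metric, then they converge smoothly in the Cheeger-Gromov sense, by regularity in harmonic coordinates \cite{And90}. Second, two Ricci-flat K\"ahler metrics are deformations of each other whenever their complex structures are connected through compact K\"ahler manifolds. Indeed, along a path of such complex structures one can choose a smooth path of K\"ahler forms with prescribed endpoints, by the Kodaira-Spencer stability theorem and the convexity of the set of K\"ahler forms. The Ricci-flat metrics given by Yau's theorem in the corresponding classes vary smoothly, by uniqueness and the implicit function theorem.

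\begin{proof}[Proof of Proposition \ref{prpex}]
(a) We argue by induction on $m$ and assume $m\geq2$. By the Cheeger-Gromoll theorem \cite{CG71}, the universal cover of $K$ is a product $V\times Y$, where $V\neq0$ is Euclidean and $Y$ is compact and simply connected. The group $\pi=\pi_1(K)$ acts on each factor, and the isometry group of $Y$ is finite by Bochner's theorem.

If $Y$ is a point, then $K$ is flat and we choose a different splitting, as in \cite{BDP18}. By a theorem of Hiss and Szczepa\'nski \cite{HS91}, the holonomy group preserves a nonzero proper subspace of $\R^m$ spanned by translations in $\pi$. In this case we let $V$ be that subspace and $Y=V^\perp$. The translations in $\pi$ have finite index, and they project to a lattice in $Y$.

In both cases $Y$ has positive dimension, and $\pi$ acts on it through a discrete group $\Gamma$ of isometries. Let $\pi_0$ be the kernel of $\pi\to\Gamma$. We choose $y\in Y$ with trivial stabilizer in $\Gamma$, and a small ball $B$ around $y$. The fibre $F=V/\pi_0$ of $K\to Y/\Gamma$ over $y$ is a closed flat manifold, and $F\times B$ embeds isometrically in $K$. Multiplying the metric of $Y$ by $s^2$ gives a path of Ricci-flat metrics on $K$. Based on this fibre, they converge to $F\times\R^{\dim Y}$ as $s\to\infty$. By induction, $F$ is collapsible.

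\smallskip
(b) and (c). We use the following theorem of Tosatti, Weinkove and Yang \cite{TWY18}. Let $X$ be a projective Calabi-Yau manifold, and let $f:X\to Z$ be a surjective morphism with connected fibres onto a normal projective variety, with $0<\dim Z<\dim X$. Let $\omega_Z$ be an ample class on $Z$, let $\omega_X$ be a K\"ahler class on $X$, and let $k_t$ be the Ricci-flat metric in the class $tf^*\omega_Z+\omega_X$. If $p$ lies on a general fibre $F$, then $(X,k_t,p)$ converges as $t\to\infty$ to $\C^{\dim Z}\times F$, where $F$ carries a Ricci-flat K\"ahler metric.

By (a), $X$ is collapsible if $F$ is a torus. This applies to projective elliptic K3 surfaces. All K3 surfaces are K\"ahler and deformation equivalent, so (b) follows. The same theorem then covers the case where $F$ is a K3 surface. For a threefold, the general fibre has trivial canonical bundle and dimension one or two, so it is a torus or a K3 surface.

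\smallskip
(d) These hypersurfaces form a connected family, so it is enough to consider
\[
X_s=\Big\{Z_0\cdots Z_{q+1}+e^{-s}\sum_jZ_j^{q+2}=0\Big\},\qquad s\gg1 .
\]
Li \cite{Li22} proved that, along a sequence $s\to\infty$, their Ricci-flat metrics are asymptotically semi-flat in the generic region. This means in particular that there are a ball $B\subset\R^q$, a smooth function $\phi$ on $B$ with positive definite Hessian, and open subsets of $X_s$ identified with $B\times\T^q$, on which the suitably normalized metric is
\[
(1+o(1))\sum_{i,j}\partial_i\partial_j\phi(y)\,\big(s^2\,dy^idy^j+d\theta^id\theta^j\big).
\]
The pointed limit is the product of $\R^q$ with a flat torus, which is collapsible by (a).

\smallskip
(e) The twisted connected sum construction \cite{Kov03,CHNP15} gives a metric of holonomy $G_2$ for each sufficiently large neck length. These metrics depend smoothly on the neck length, up to diffeomorphisms \cite{Nor09}. Based in the middle of the neck, they converge to $\R\times\T^2\times S$, where $S$ is a K3 surface. The factor $\T^2\times S$ is collapsible by (a).
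\end{proof}

\begin{rk}\label{rkmore}\normalfont
The argument for (d) applies to any maximal degeneration for which the semi-flat approximation is known; see \cite{Li26} for recent progress on the general case. Moreover, collapsibility enters the proof of Theorem \ref{thmain} only through the existence of an elementary $n$-bubble. Consider Joyce's resolutions of $\T^7/\Z_2^3$ and $\T^8/\Z_2^4$, which have holonomy $G_2$ and $Spin(7)$ \cite{Joy00}. If the torus is rectangular with sides $1,i,\dots,i$ and the gluing parameter tends to zero fast enough, the metrics converge at suitable points to $\R^{m-1}\times S^1$. By Lemma \ref{lmloc} and Proposition \ref{prpdef}, for fixed $n$ and large $i$ the theorem holds for these metrics and for all their deformations.
\end{rk}

\section{Prescribing the topology}\label{sectop}

\subsection{Existence of data}
The following criterion holds for every Ricci-flat $K$.

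\begin{prp}\label{prppsc}
For a Kaluza-Klein manifold $M$, the following are equivalent:
\begin{enumerate}
\item $\widehat M$ has a metric of positive scalar curvature;
\item $M$ has an admissible metric with $R_g\geq0$;
\item $M$ has an admissible scalar-flat metric.
\end{enumerate}
\end{prp}

\begin{proof}
Clearly (3) implies (2). If $g$ is as in (2), then $R_{g_T}\geq0$ outside $A_T$, and $|R_{g_T}|\leq CT^{-\sigma}r^{-2}$ on $A_T$. By \eqref{hardy}, $g_T$ is coercive for large $T$, and Lemma \ref{lmsolve} gives (3).

We show that (2) implies (1). Let $h$ be a metric on $S^n=\R^n\cup\{\infty\}$ which is Euclidean near $I_2$ and satisfies $R_h\geq0$, $R_h\not\equiv0$. One can take the boundary of a smooth convex body of revolution with a flat face. Let $h_T$ be the pull-back of $T^2h$ under $x\mapsto x/T$, and let $\Omega$ be the closure of $\widehat M\setminus M_T$. The form $\int(a|\nabla u|^2+R_hu^2)$ controls the $H^1$ norm on $S^n\setminus I_1$. After scaling and integrating over $K$, we get
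\[
Q_{h_T+k,\Omega}(u)\geq c\int_\Omega\big(|\nabla u|^2+T^{-2}u^2\big),
\]
with $c$ independent of $T$. We equip $\widehat M$ with $g_T$ on $M_{2T}$ and with $h_T+k$ elsewhere. By \eqref{trunc}, this metric is positive on $\Omega$ for large $T$, and by (P2) it is positive on $\widehat M$. A conformal change by the first eigenfunction of $L$ gives positive scalar curvature.

We show that (1) implies (2). The submanifold $\{\infty\}\times K$ has a tubular neighbourhood $D^n\times K$, and its codimension is $n\geq3$. We apply the Gromov-Lawson construction \cite{GL80} in the form given in \cite{EF21}. It provides a metric of positive scalar curvature on $\widehat M$ which equals $g_{tor}+k$ on $D^n\times K$. Here $g_{tor}$ is rotationally symmetric, and near $\partial D^n$ it is a round cylinder of some radius $\rho_0$. We remove $D^n\times K$ and attach $[0,\infty)\times S^{n-1}\times K$ with the metric $dt^2+\rho(t)^2g_{S^{n-1}}+k$, where
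\[
\rho''=\beta(t)\,\frac{(n-2)(1-\rho'^2)}{2\rho},\qquad\rho(0)=\rho_0,\quad\rho'(0)=0 .
\]
Here $\beta:[0,\infty)\to[0,1]$ is smooth, vanishes near $0$, and equals $1$ for $t\geq1$. The solution is global and satisfies $0\leq\rho'<1$. The scalar curvature is
\[
(n-1)(n-2)(1-\beta)(1-\rho'^2)\rho^{-2}\geq0 .
\]
For $t\geq1$, the quantity $\rho^{n-2}(1-\rho'^2)$ is constant, so the metric is the product of a Schwarzschild metric with $k$. After a radial change of coordinates, we obtain an admissible metric on $M$.
\end{proof}

\subsection{The case of a spin universal cover}
Witten's argument is known to tolerate additional complete ends; see for instance \cite{CZ24}. We include the short proof.

\begin{prp}\label{prpspin}
Let $K$ be simply connected with a nonzero parallel spinor, and let the universal cover $\widetilde M$ of $M$ be spin. Then $E(g)\geq0$ for every admissible metric on $M$ with $R_g\geq0$.
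\end{prp}

\begin{proof}
The end of $M$ is simply connected, so it lifts isometrically to the complete manifold $\widetilde M$. We fix one lift. Its spin structure is unique, and so it carries a $\zeta$-parallel spinor of unit length. We use the following computation of Dai \cite{Dai04}, which takes place entirely in the end. When this spinor is transferred to the metric $g$, it becomes a unit spinor $\psi_0$ with $|\nabla\psi_0|=O(r^{-1-\sigma})$. The boundary term of the Lichnerowicz formula for $\psi_0$ on $S_r\times K$ converges to $cE(g)$, for a constant $c>0$.

We cut off $\psi_0$ so that it is supported in the chosen end. Let $D$ be the Dirac operator of $\widetilde M$. For $\psi=\psi_0+\xi$, with $\xi$ smooth and compactly supported, we get
\[
cE(g)=\int_{\widetilde M}\Big(|\nabla\psi|^2+\frac{R_g}4|\psi|^2-|D\psi|^2\Big)\geq-\|D\psi_0+D\xi\|_{L^2}^2 .
\]
Since $D\psi_0\in L^2$, it remains to show that the spinors $D\xi$ are dense in $L^2$. If $\phi\in L^2$ is orthogonal to all of them, then $\phi$ is smooth and $D\phi=0$. By completeness, there are compactly supported functions $\beta_j$, equal to $1$ on an exhausting sequence of sets, with $|\nabla\beta_j|\leq1/j$. The Lichnerowicz formula gives
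\[
\|\nabla(\beta_j\phi)\|_{L^2}\leq\|D(\beta_j\phi)\|_{L^2}\leq j^{-1}\|\phi\|_{L^2}.
\]
So $\phi$ is parallel, and it vanishes because $\widetilde M$ has infinite volume.
\end{proof}

\subsection{The remaining case}
If the universal cover is not spin, the topology created by the bubbles can be removed. This rests on a standard fact, of the kind used in \cite{GL80}.

\begin{lm}\label{lmtop}
Suppose that $d\geq5$ and that the universal cover of $M$ is not spin. Let $M'$ be obtained from $M$ by surgeries on finitely many disjoint null-homotopic framed circles. Then surgeries on finitely many disjoint framed $2$-spheres turn $M'$ into a manifold diffeomorphic to $M$, by a diffeomorphism which is the identity near infinity.
\end{lm}

\begin{proof}
Since $d\geq5$, the circles bound disjoint embedded discs. A disc determines a framing of its boundary, made of the outward conormal and a trivialization of the normal bundle of the disc. Up to homotopy and reflection a circle has exactly two framings, because $\pi_1(SO(d-1))=\Z_2$.

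By the Hurewicz theorem, the class $w_2(\widetilde M)\neq0$ is nonzero on some sphere. By general position, $M$ therefore contains an embedded $2$-sphere with nontrivial normal bundle. Taking the connected sum of a disc with a copy of this sphere exchanges the two framings of its boundary. We can thus choose the discs, still disjoint and embedded, so that each one induces the given framing.

A neighbourhood of such a disc is a ball in which the framed circle is the standard one, namely the core of the first piece of
\[
S^d=(S^1\times D^{d-1})\cup(D^2\times S^{d-2}).
\]
Surgery on it amounts to a connected sum with $S^2\times S^{d-2}$ inside the ball. Surgery on $S^2\times\{pt\}$ turns this summand back into $(S^2\times D^{d-2})\cup(D^3\times S^{d-3})=S^d$.
\end{proof}

We also use the surgery theorem of Gromov and Lawson \cite{GL80} in its local form. If the scalar curvature is positive near a framed sphere of codimension at least three, then the manifold obtained by surgery has a metric which is unchanged outside a small neighbourhood of the sphere, and which has positive scalar curvature on the modified part.

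\begin{proof}[Proof of Theorem \ref{thmain}]
Statements (i) and (ii) follow from Propositions \ref{prppsc} and \ref{prpspin}. To prove (iii), we fix $E_0\in\R$. A closed Ricci-flat manifold of dimension at most three is flat, and hence not simply connected. So $m\geq4$ and $d\geq7$.

By Proposition \ref{prppsc}, $M$ has an admissible metric of non-negative scalar curvature. By Corollary \ref{corbub}, there is an elementary $n$-bubble over $(K,k)$. Proposition \ref{prpwall} then gives a coercive metric $g'$ with $-\mu(g')<E_0$, on a manifold $M'$ obtained from $M$ by surgeries on circles in the end. These circles are null-homotopic, since the end is simply connected. By Lemma \ref{lmtop}, we recover $M$ from $M'$ by surgeries on $2$-spheres, whose codimension is $d-2\geq3$.

Let $f\in C_c^\infty(M')$ be non-negative, and positive on these spheres. The solution $\varphi_{sf}$ of Lemma \ref{lmsolve} is an affine function of $s\geq0$. By \eqref{flux}, so is the mass of $\varphi_{sf}^{4/(d-2)}g'$, which equals $-\mu(g')$ at $s=0$. We fix $s>0$ so small that this mass is less than $E_0$. The scalar curvature of this metric is non-negative, and positive on the spheres. The surgery theorem produces a metric $\hat g$ on $M$ with $R_{\hat g}\geq0$ which equals $\varphi_{sf}^{4/(d-2)}\zeta$ near infinity. In particular $E(\hat g)<E_0$.

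Let $\psi$ be a smooth positive function on $M$, equal to $\varphi_{sf}$ near infinity, and let $g=\psi^{-4/(d-2)}\hat g$. By Lemma \ref{lmsuper}, $g$ is coercive and $-\mu(g)\leq E(\hat g)<E_0$. Lemma \ref{lmall} gives an admissible scalar-flat metric on $M$ of mass $E_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cormain}]
The closed manifold $\widehat M$ is simply connected, is not spin, and has dimension at least five. By \cite{GL80}, it has a metric of positive scalar curvature. So Theorem \ref{thmain}(iii) applies.

For the last statement we follow \cite{Loh99}. Take a scalar-flat metric $\varphi_0^{4/(d-2)}g$ of negative mass, with $g$ coercive. By \eqref{flux}, we have $\varphi_0=1+\alpha r^{2-n}+O(r^{1-n})$ with $\alpha<0$. We choose $r_1$ and $\ep>0$ such that $g=\zeta$ for $r\geq r_1$ and $\varphi_0<1-2\ep$ on $\{r=r_1\}$. Let $\beta$ be a smooth concave non-decreasing function, with $\beta(t)=t$ for $t\leq1-2\ep$, which is constant for $t\geq1-\ep$. We set $\psi=\beta(\varphi_0)/\beta(1)$ on $\{r\geq r_1\}$, and $\psi=\varphi_0/\beta(1)$ elsewhere. Then $\psi$ is smooth and positive, $\psi=1$ near infinity, and $L_g\psi\geq0$. Since $\psi\neq\varphi_0$, the uniqueness in Lemma \ref{lmsolve} shows that $L_g\psi\not\equiv0$. The metric $\psi^{4/(d-2)}g$ has the required properties.
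\end{proof}

\begin{thebibliography}{ABWY23}

\bibitem[ABWY23]{ABWY23}
L.~Andersson, P.~Blue, Z.~Wyatt, and S.-T. Yau.
\newblock Global stability of spacetimes with supersymmetric compactifications.
\newblock {\em Anal. PDE}, 16:2079--2107, 2023.

\bibitem[And90]{And90}
M.~T. Anderson.
\newblock Convergence and rigidity of manifolds under Ricci curvature bounds.
\newblock {\em Invent. Math.}, 102:429--445, 1990.

\bibitem[BDP18]{BDP18}
R.~G. Bettiol, A.~Derdzinski, and P.~Piccione.
\newblock Teichm\"uller theory and collapse of flat manifolds.
\newblock {\em Ann. Mat. Pura Appl.}, 197:1247--1268, 2018.

\bibitem[BH91]{BH91}
D.~Brill and G.~T. Horowitz.
\newblock Negative energy in string theory.
\newblock {\em Phys. Lett. B}, 262:437--443, 1991.

\bibitem[B\'O91]{BO91}
R.~Beig and N.~\'O~Murchadha.
\newblock Trapped surfaces due to concentration of gravitational radiation.
\newblock {\em Phys. Rev. Lett.}, 66:2421--2424, 1991.

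\bibitem[BP89]{BP89}
D.~Brill and H.~Pfister.
\newblock States of negative total energy in Kaluza-Klein theory.
\newblock {\em Phys. Lett. B}, 228:359--362, 1989.

\bibitem[BW26]{BW26}
S.~Brendle and Y.~Wang.
\newblock A dimension descent scheme for the positive mass theorem in arbitrary dimension.
\newblock arXiv:2604.08473.

\bibitem[CB81]{CB81}
M.~Cantor and D.~Brill.
\newblock The Laplacian on asymptotically flat manifolds and the specification of scalar curvature.
\newblock {\em Compositio Math.}, 43:317--330, 1981.

\bibitem[CG71]{CG71}
J.~Cheeger and D.~Gromoll.
\newblock The splitting theorem for manifolds of nonnegative Ricci curvature.
\newblock {\em J. Differential Geom.}, 6:119--128, 1971.

\bibitem[CHNP15]{CHNP15}
A.~Corti, M.~Haskins, J.~Nordstr\"om, and T.~Pacini.
\newblock $G_2$-manifolds and associative submanifolds via semi-Fano 3-folds.
\newblock {\em Duke Math. J.}, 164:1971--2092, 2015.

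\bibitem[CLSZ21]{CLSZ21}
J.~Chen, P.~Liu, Y.~Shi, and J.~Zhu.
\newblock Incompressible hypersurface, positive scalar curvature and positive mass theorem.
\newblock arXiv:2112.14442.

\bibitem[CZ24]{CZ24}
S.~Cecchini and R.~Zeidler.
\newblock The positive mass theorem and distance estimates in the spin setting.
\newblock {\em Trans. Amer. Math. Soc.}, 377, 2024.

\bibitem[Dai04]{Dai04}
X.~Dai.
\newblock A positive mass theorem for spaces with asymptotic SUSY compactification.
\newblock {\em Comm. Math. Phys.}, 244:335--345, 2004.

\bibitem[EF21]{EF21}
J.~Ebert and G.~Frenck.
\newblock The Gromov-Lawson-Chernysh surgery theorem.
\newblock {\em Bol. Soc. Mat. Mex.}, 27, 2021.

\bibitem[GL80]{GL80}
M.~Gromov and H.~B. Lawson.
\newblock The classification of simply connected manifolds of positive scalar curvature.
\newblock {\em Ann. of Math.}, 111:423--434, 1980.

\bibitem[GMSV20]{GMSV20}
I.~Garc\'ia~Etxebarria, M.~Montero, K.~Sousa, and I.~Valenzuela.
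\newblock Nothing is certain in string compactifications.
\newblock {\em J. High Energy Phys.}, 12:032, 2020.

\bibitem[HHM03]{HHM03}
T.~Hertog, G.~T. Horowitz, and K.~Maeda.
\newblock Negative energy density in Calabi-Yau compactifications.
\newblock {\em J. High Energy Phys.}, 05:060, 2003.

\bibitem[HS91]{HS91}
G.~Hiss and A.~Szczepa\'nski.
\newblock On torsion free crystallographic groups.
\newblock {\em J. Pure Appl. Algebra}, 74:39--56, 1991.

\bibitem[HSW23]{HSW23}
C.~Huneau, A.~Stingo, and Z.~Wyatt.
\newblock The global stability of the Kaluza-Klein spacetime.
\newblock arXiv:2307.15267.

\bibitem[HV21]{HV21}
C.~Huneau and C.~V\^alcu.
\newblock Einstein constraint equations for Kaluza-Klein spacetimes.
\newblock arXiv:2111.14395.

\bibitem[Joy00]{Joy00}
D.~D. Joyce.
\newblock {\em Compact Manifolds with Special Holonomy}.
\newblock Oxford University Press, 2000.

\bibitem[Kov03]{Kov03}
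A.~Kovalev.
\newblock Twisted connected sums and special Riemannian holonomy.
\newblock {\em J. Reine Angew. Math.}, 565:125--160, 2003.

\bibitem[Li22]{Li22}
Y.~Li.
\newblock Strominger-Yau-Zaslow conjecture for Calabi-Yau hypersurfaces in the Fermat family.
\newblock {\em Acta Math.}, 229:1--53, 2022.

\bibitem[Li26]{Li26}
Y.~Li.
\newblock Valuative independence and metric SYZ conjecture.
\newblock arXiv:2605.00516.

\bibitem[Loh99]{Loh99}
J.~Lohkamp.
\newblock Scalar curvature and hammocks.
\newblock {\em Math. Ann.}, 313:385--407, 1999.

\bibitem[LSZ21]{LSZ21}
P.~Liu, Y.~Shi, and J.~Zhu.
\newblock Positive mass theorems of ALF and ALG manifolds.
\newblock arXiv:2103.11289.

\bibitem[Min09]{Min09}
V.~Minerbe.
\newblock A mass for ALF manifolds.
\newblock {\em Comm. Math. Phys.}, 289:925--955, 2009.

\bibitem[Mos65]{Mos65}
J.~Moser.
\newblock On the volume elements on a manifold.
\newblock {\em Trans. Amer. Math. Soc.}, 120:286--294, 1965.

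\bibitem[MS15]{MS15}
C.~Mantoulidis and R.~Schoen.
\newblock On the Bartnik mass of apparent horizons.
\newblock {\em Classical Quantum Gravity}, 32:205002, 2015.

\bibitem[Nor09]{Nor09}
J.~Nordstr\"om.
\newblock Deformations of glued $G_2$-manifolds.
\newblock {\em Comm. Anal. Geom.}, 17:481--503, 2009.

\bibitem[SY79]{SY79}
R.~Schoen and S.-T. Yau.
\newblock On the proof of the positive mass conjecture in general relativity.
\newblock {\em Comm. Math. Phys.}, 65:45--76, 1979.

\bibitem[TWY18]{TWY18}
V.~Tosatti, B.~Weinkove, and X.~Yang.
\newblock The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits.
\newblock {\em Amer. J. Math.}, 140:653--698, 2018.

\bibitem[Wit81]{Wit81}
E.~Witten.
\newblock A new proof of the positive energy theorem.
\newblock {\em Comm. Math. Phys.}, 80:381--402, 1981.

\bibitem[Wit82]{Wit82}
E.~Witten.
\newblock Instability of the Kaluza-Klein vacuum.
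\newblock {\em Nucl. Phys. B}, 195:481--492, 1982.

\end{thebibliography}
\end{document}
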